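\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\off}{\text{ off }}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\mathfrak t}
\newcommand{\lf}{\mathfrak l}
\newcommand{\wf}{\mathfrak w}

\begin{document}
\title{Renormalisation with obstacles for percolation:\\
The triangle condition forces $d>6$ and $\eta=0$}
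\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finite-range Bernoulli percolation on $\Z^d$ satisfies the triangle condition if and only if $d>6$ and the critical two-point function is asymptotic to a multiple of $\|x\|_2^{2-d}$. In particular, the triangle condition fails in every dimension $d\le 6$. This replaces the pointwise hypothesis in a recent theorem of Blanc-Renaudie by the finiteness of the triangle diagram, and removes its assumption on the dimension. The proof uses no small parameter and no lace expansion. It rests on a second-order differential inequality for the probability of a connection that avoids one obstacle at each end.
\end{abstract}

\section{Introduction}
\subsection{Motivation and main results}
Fix $d\ge2$ and $L\ge1$, and join $x,y\in\Z^d$ by an edge, written $x\sim y$, when $0<\|x-y\|_1\le L$. We consider Bernoulli bond percolation on this graph, with parameter $p$ and critical point $p_c$. Let $\langle x\rangle=\max(1,\|x\|_2)$ and
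\[
\tau_p(x)=\P_p(0\lr x),\qquad \chi(p)=\sum_x\tau_p(x),\qquad
\xi_2(p)^2=\frac1{\chi(p)}\sum_x\|x\|_2^2\,\tau_p(x).
\]

The mean-field theory of percolation is built on two hypotheses. The first is the triangle condition of Aizenman and Newman \cite{AN},
\begin{equation}\label{T}\tag{T}
\nabla(p_c)<\infty,\qquad\text{where }\nabla(p)=\tau_p*\tau_p*\tau_p(0).
\end{equation}
It determines the exponents that describe the volume of clusters \cite{AN,BA,Hut}. The second is that, for some $\mathsf A>0$,
\begin{equation}\label{A}\tag{A}
\tau_{p_c}(x)\sim\mathsf A\langle x\rangle^{2-d}\qquad\text{as }x\to\infty .
\end{equation}
This, or its up-to-constants form, is the input for results on how clusters sit in space, such as the one-arm exponent and the correlation length \cite{KN,HMS,PS}. For $d>6$, \eqref{A} implies \eqref{T} by summation. Both hold when $d\ge11$ and $L=1$, and when $d>6$ and $L$ is large \cite{HS,HHS,Hara08,FH}. These proofs need a small parameter, as do the newer approaches of \cite{DP,DMPS}. Blanc-Renaudie recently found a criterion for \eqref{A} that does not.

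\begin{known}[{\cite[Theorem 1.1 and Corollary 1.2]{BR}}]
Let $d>6$ and $L\ge1$. There is a computable function $\mathsf f$ such that \eqref{A} holds if and only if there are $C>0$ and $p_0<p_c$ with $\chi(p_0)\ge\mathsf f(C)$ and $\tau_{p_0}(x)\le C\langle x\rangle^{2-d}$ for all $x$. Consequently \eqref{A} is semi-decidable.
\end{known}

This criterion assumes a pointwise bound that already has the right exponent. We show that the triangle condition, which mentions neither an exponent nor the dimension, is enough.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $L\ge1$. The following are equivalent:
\begin{itemize}
\item[(a)] The triangle condition \eqref{T} holds.
\item[(b)] $d>6$, and there is $C$ such that $\tau_{p_c}(x)\le C\langle x\rangle^{2-d}$ for all $x\in\Z^d$.
\item[(c)] $d>6$, and \eqref{A} holds.
\end{itemize}
\end{theorem}

The new implication is (a)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is the theorem of \cite{BR}. Every result proved under (c) therefore holds under \eqref{T} alone. We also obtain an unconditional statement.

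\begin{corollary}\label{cor:low}
For every $2\le d\le6$ and every $L\ge1$, we have $\nabla(p_c)=\infty$.
\end{corollary}

The criterion of \cite{BR} now holds with a bound on $\nabla(p_0)$ in place of the pointwise bound.

\begin{corollary}\label{cor:finite}
Let $d\ge2$ and $L\ge1$. There is a computable $\mathsf g:\N\to\N$ such that (a)--(c) hold if and only if there are $K\in\N$ and $p_0<p_c$ with $\nabla(p_0)\le K$ and $\chi(p_0)\ge\mathsf g(K)$.
\end{corollary}

The main step towards Theorem \ref{thm:main} is to show that \eqref{T} fixes the correlation length.

\begin{theorem}\label{thm:gyration}
Let $d\ge2$ and $L\ge 1$, and assume \eqref{T}. There are $C_\chi,C_\xi,c,C>0$ such that, as $p\uparrow p_c$,
\[
\chi(p)\sim\frac{C_\chi}{p_c-p},\qquad \xi_2(p)\sim\frac{C_\xi}{\sqrt{p_c-p}},\qquad
\sum_x\tau_p(x)\,e^{c\|x\|_2/\sqrt{\chi(p)}}\le C\chi(p).
\]
\end{theorem}

\paragraph{Other notations}
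We set $p=1-e^{-\beta}$, index quantities by $\beta$, and often drop this index. We write $\partial$ for the derivative in $\beta$, $\tau_c$ for the critical two-point function, and $\beta_0=\beta_c/2$. Unless stated otherwise, $\beta\in[\beta_0,\beta_c)$. Let $D(x)=\1_{x\sim0}$, $\Omega=\|D\|_1$ and $\Lambda_R=[-R,R]^d\cap\Z^d$. The vertex set of the cluster of $x$ is $\C(x)$, and $\C=\C(0)$. A connection is \emph{off} $S$ if it uses a path with no vertex in $S$, endpoints included. We write $f^{*n}$ for convolution powers and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. Integrals in $k$ are normalised and taken over $[-\pi,\pi]^d$. Constants $c,C>0$ may depend on $d$, $L$ and $\nabla(p_c)$, and change from line to line.

\subsection{About the proofs}
Let $Z(m)=\sum_xe^{mx_1}\tau(x)$. If $\partial Z(m)/Z(m)^2$ did not depend on $m$, then $1/Z(0)-1/Z(m)$ would not depend on $\beta$, and $\xi_2^2$ would be proportional to $\chi$. We prove that this is true up to errors that are summable over the scales of $\chi$. Summability, rather than mere smallness, is what reaches $d=6$.

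In Section \ref{sec:prelim}, we show that \eqref{T} makes the square diagram, divided by $\chi$, summable over scales. All later errors are bounded in terms of this quantity.

In Section \ref{sec:diagrams}, we introduce the two-point function $G(S,T)$ with an obstacle $S$ at one end and an obstacle $T$ at the other. Its second derivative counts chains of three clusters. Viewing the middle cluster as an obstacle for the other two gives a closed quadratic equation for $G$, up to square diagrams.

In Section \ref{sec:soft}, we show that $G(S,T)$ asymptotically factorises at $m=0$. The reason is that clusters merge as $\beta$ increases, which averages out their local statistics. This step gives no rate, and it takes the place of a small parameter.

In Section \ref{sec:summable}, we obtain the rate. The second derivative of the factorisation defect is quadratic in the defect, so a defect that is small is summable.

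Section \ref{sec:flow} deduces Theorem \ref{thm:gyration} and $d>6$, using the Schwarz lemma in $m$. Section \ref{sec:pointwise} passes from these averaged bounds to the pointwise one.

\subsection{Further remarks}
\textbf{Earlier work.} From \cite{BR} we take the idea of keeping the interaction between adjacent clusters exactly, so that only square diagrams remain as errors. The asymptotics of $\chi$ and $\xi_2$ are proved there, with error terms, under \eqref{A}. The one for $\chi$ first appeared in \cite{BRN}, where clusters are also studied through their coalescence. Factorisation statements related to Proposition \ref{pro:soft} were proved in \cite{CCHS,BRH}, from two-point estimates or from the lace expansion. Renormalisation by differential inequalities in $p$ is central to \cite{DMPS}, and exponential tilts were used for the correlation length in \cite{Hara90}. The opening of a path in Lemma \ref{lem:dissip} is a version of the local modification of \cite{AN}.

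The hyperscaling inequalities of \cite{CC,Tas} show that the mean-field exponents cannot all hold when $d<6$. They take a spatial exponent as input, and they do not exclude $d=6$. The Ising analogue of Corollary \ref{cor:low}, the divergence of the bubble diagram for $d=3,4$, was proved in \cite{DPIsing} using reflection positivity.

\textbf{What is not proved.} We do not prove \eqref{T} for the nearest-neighbour model in dimensions $7\le d\le10$. We show that it is all that is missing for \eqref{A} there. Corollary \ref{cor:low} gives no rate of divergence, and does not by itself show that the volume exponents differ from their mean-field values. Corollary \ref{cor:finite} is a formal consequence of Theorem \ref{thm:main} and \cite{BR}, and $\mathsf g$ is not explicit. Only this corollary and (b)$\Rightarrow$(c) use results of \cite{BR}.

\section{The square diagram and exponential tilts}\label{sec:prelim}
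From here to the end of Section \ref{sec:pointwiseproof} we assume \eqref{T}.

\subsection{Classical facts}
We use the BK inequality and the tree-graph inequality
\[
\P(x\lr y,\ x\lr z)\le\sum_w\tau(x-w)\tau(y-w)\tau(z-w).
\]
Below $\beta_c$ the size of $\C$ has an exponential tail, and $\chi\to\infty$ as $\beta\uparrow\beta_c$; see \cite{Gri}. The exponential tail justifies repeated use of Russo's formula $\partial\,\E F=\sum_e\E[F(\omega\cup e)-F(\omega)]$ for the functions of clusters that we consider. With the BK and Harris inequalities we get
\begin{equation}\label{eq:basic}
\partial\tau\le\tau*D*\tau,\qquad
\tau_{\beta+\delta}\le\sum_{j\ge0}\delta^j(\tau_\beta*D)^{*j}*\tau_\beta,\qquad
D*\tau\le C\tau .
\end{equation}
The first two inequalities hold for all $\beta\ge0$. By \emph{mass transport} we mean the identity $\E F(\omega,0)=\E[|\C|^{-1}\sum_{x\in\C}F(\omega,x)]$ for translation-invariant $F$. It gives $\hat\tau(k)=\E[|\sum_{x\in\C}e^{ik\cdot x}|^2/|\C|]\ge0$.

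Under \eqref{T} the following are known \cite{AN,BA,Hut}:
\begin{equation}\label{eq:known}
\Gamma:=\frac{\partial\chi}{\chi^2}\in[c,\Omega],\qquad \P_{\beta_c}(|\C|=\infty)=0,\qquad
\tau_c^{*3}\le\nabla(p_c),\qquad\lim_{x\to\infty}\tau_c^{*3}(x)=0 .
\end{equation}
Hence $\chi\asymp(\beta_c-\beta)^{-1}$. We often use the variable
\[
t=\log\chi,\qquad dt=\Gamma\chi\,d\beta\asymp\chi\,d\beta .
\]
A nonnegative function on $[\beta_0,\beta_c)$ is \emph{summable} if it is integrable with respect to $dt$.

\subsection{The square diagram is summable}
By \eqref{T}, $\tau_c\in\ell^2$, and $\tau\uparrow\tau_c$ in $\ell^2$. So $\hat\tau_c\ge0$, and $\int\hat\tau_c^3\le\nabla(p_c)$ by Fatou's lemma. Let $g=\chi^{-1}\int\hat\tau^2\hat\tau_c^2$. Then
\begin{equation}\label{eq:g}
\|\tau^{*4}\|_\infty\le\|\tau^{*2}*\tau_c^{*2}\|_\infty=\chi g .
\end{equation}

\begin{lemma}\label{lem:g}
The function $g$ is bounded and summable, and tends to $0$ as $\beta\uparrow\beta_c$.
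\end{lemma}
\begin{proof}
Let $J=\chi g$. Using $\int\hat\tau^4\le J$, Cauchy--Schwarz and $\hat\tau\le\chi$, we get
\[
J\le J^{1/2}\Big(\int_{\hat\tau_c\le\chi}\hat\tau_c^4\Big)^{1/2}+\chi^2\int_{\hat\tau_c>\chi}\hat\tau_c^2 .
\]
Therefore $g\le2\int\hat\tau_c^3\min(\hat\tau_c/\chi,\chi/\hat\tau_c)$. The minimum is at most $1$, tends to $0$, and has integral at most $2$ with respect to $dt$.
\end{proof}

\subsection{Admissible tilts}
For $m\in\mathbb C$ and $\kappa\ge0$, let
\[
Z(m)=\sum_xe^{mx_1}\tau(x)=\sum_x\cosh(mx_1)\tau(x),\qquad H(\kappa)=\frac{Z(\kappa)}\chi-1,\qquad
\sigma^2=\frac1{\chi^2}\sum_xx_1^2\,\tau(x).
\]
Expanding $\cosh$, and using $\tau\le1$ for the last inequality, we have for $0\le\lambda\le1$,
\begin{equation}\label{eq:H}
|Z(m)-\chi|\le\chi H(|m|),\qquad H(\lambda\kappa)\le\lambda^2H(\kappa),\qquad
H(\kappa)\ge\tfrac12\kappa^2\sigma^2\chi\ge c\kappa^2\chi^{2/d}.
\end{equation}

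\begin{lemma}\label{lem:gronwall}
There is $C_1\ge1$ such that the following holds for $\beta_0\le s\le\beta<\beta_c$. If $H_s(\kappa)(\chi_\beta/\chi_s)^{C_1}\le1/2$, then $H_\beta(\kappa)\le H_s(\kappa)(\chi_\beta/\chi_s)^{C_1}$.
\end{lemma}
\begin{proof}
By the second inequality in \eqref{eq:basic}, $1/Z(\kappa)$ is continuous in $\beta$. As long as $H(\kappa)\le1$, we have $\kappa^2\le CH(\kappa)$ by \eqref{eq:H}, and so
\[
\partial(\chi H)\le\sum_x(\cosh(\kappa x_1)-1)(\tau*D*\tau)(x)\le\Omega(1+C\kappa^2)Z(\kappa)^2-\Omega\chi^2\le C\chi^2H .
\]
Thus $dH/dt\le C_1H$.
\end{proof}

Let $\alpha=1/(2d)$ and $\eps_0\in(0,1/2]$. We fix $\eps_0$ in Lemma \ref{lem:theta}, and no constant before that point depends on it. A pair $(\beta,\kappa)$ with $0\le\kappa\le\chi_\beta^{-\alpha}$ is \emph{admissible} if
\[
H_s(2\kappa_s)\le\eps_0\quad\text{for all }s\in[\beta_0,\beta],\qquad\text{where }\kappa_s=\kappa(\chi_\beta/\chi_s)^\alpha .
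\]
In that case $(s,\kappa')$ is admissible for all $s\in[\beta_0,\beta]$ and $\kappa'\le\kappa_s$. Moreover $\chi/2\le|Z(m)|\le2\chi$ for $|m|\le\kappa$. The next lemma reduces tilted diagrams to ordinary ones.

\begin{lemma}\label{lem:dom}
If $(\beta,\kappa)$ is admissible, there is an even function $\rho\ge0$ with $\|\rho\|_1\le C$ such that $\tf:=\rho*\tau$ satisfies $e^{\kappa|x_1|}\tau(x)\le\tf(x)$ for all $x$.
\end{lemma}
\begin{proof}
Suppose that $\kappa|x_1|>1+L$. By \eqref{eq:basic},
\[
\tau_\beta(x)\le2\int_0^\beta\sum_{y+u+z=x,\ |y_1|\ge|z_1|}\tau_s(y)D(u)\tau_s(z)\,ds .
\]
In this sum $\kappa|x_1|\le2\kappa|y_1|+L$. So $2\kappa|y_1|>1$, and $e^{\kappa|x_1|}\le C(\cosh(2\kappa y_1)-1)$. We may therefore take
\[
\rho=e^{1+L}\1_{\{0\}}+C\int_0^\beta D*\rho_s\,ds,\qquad\rho_s(y)=(\cosh(2\kappa y_1)-1)\tau_s(y).
\]
For $s\ge\beta_0$ we have $\|\rho_s\|_1=\chi_sH_s(2\kappa)\le\chi_s(\chi_s/\chi_\beta)^{2\alpha}$ by \eqref{eq:H}. For $s\le\beta_0$ we have $\rho_s\le\rho_{\beta_0}$. Since $\chi_s\,ds\asymp dt$, this gives $\|\rho\|_1\le C$.
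\end{proof}

In particular $\|\tf\|_1\le C\chi$, $D*\tf\le C\tf$ and $\|\tf^{*4}\|_\infty\le C\chi g$.

\section{Diagrammatic bounds with obstacles}\label{sec:diagrams}
\subsection{Main results}
In this section $(\beta,\kappa)$ is admissible and $|m|\le\kappa$. For finite sets $S,T\subset\Z^d$, let
\[
G(S,T)=G(S,T;m)=\sum_xe^{mx_1}\,\P\big(0\lr x\off S\cup(T+x)\big).
\]
We have $G(\emptyset,\emptyset)=Z$ and $G(S,T;m)=G(T,S;-m)$. Also $|G|\le C\chi$, and $|\partial G|\le C\chi^2$ by Russo's formula and BK.

The relevant obstacles are clusters seen from a neighbouring vertex. Define complex measures $\nu=\nu_m$ on finite sets, and $\nu^{(2)}$ on pairs of finite sets, by
\begin{align*}
\int f\,d\nu&=\sum_{u\sim0}\sum_xe^{mx_1}\E\big[\1_{x\in\C(u)}f(\C(u))\big],\\
\int f\,d\nu^{(2)}&=\sum_{u\sim0}\sum_y\sum_{u'\sim y}e^{my_1}\E\big[\1_{u'\in\C(u)}f(\C(u),\C(u)-y)\big].
\end{align*}
Let $\Nc$ be the class of sub-probability measures $\pi$ on finite sets for which there is $\varrho\ge0$ with $\|\varrho\|_1\le1$ and
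\[
\pi(\{B:z\in B\})\le(\varrho*\tau_c^{*2})(z)\qquad\text{for all }z .
\]
This class depends neither on $\beta$ nor on $m$.

\begin{lemma}\label{lem:nu}
There is $\pi_\beta\in\Nc$, depending on $(\beta,\kappa)$, such that $|\nu|$ and both marginals of $|\nu^{(2)}|$ are at most $C\chi\pi_\beta$.
\end{lemma}
\begin{proof}
Define $\nu^+$ like $\nu$, with $e^{\kappa|x_1|}$ in place of $e^{mx_1}$. The three measures are at most $C\nu^+$; for the second marginal, translate by $-y$. The mass of $\nu^+$ is at most $C\chi$. By the tree-graph inequality, $\nu^+(\{B:z\in B\})\le C\chi(\tf*\tau)(z)\le C\chi(\rho*\tau_c^{*2})(z)$.
\end{proof}

\begin{proposition}\label{pro:diagrams}
There is a function $W\ge0$ on finite sets, depending on $(\beta,\kappa)$, with $W(\emptyset)=0$ and $\int W\,d\pi\le Cg$ for all $\pi\in\Nc$, such that
\begin{align}
\Big|\partial G(S,\emptyset)-\int G(S,B)\,d\nu(B)\Big|&\le C\chi^2\min(1,W(S)),\label{eq:I}\\
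\Big|\partial^2G(S,T)-2\int G(S,B)G(B',T)\,d\nu^{(2)}(B,B')\Big|&\le C\chi^3\min(1,g+W(S)+W(T)).\label{eq:II}
\end{align}
\end{proposition}

\subsection{Proof of Proposition \ref{pro:diagrams}}
Let $\lf(x)=\tf(x)\tf^{*3}(x)$, so that $\|\lf\|_1=\tf^{*4}(0)\le C\chi g$. Set
\[
W(S)=\sum_{z\in S}\wf(z),\qquad
\wf=\frac{\tf^{*2}}\chi+\frac{\tf^{*3}}{\chi^2}+\frac{\tf*\lf}\chi+\frac{\tf^{*2}*\lf}{\chi^2}.
\]
For $\pi\in\Nc$ we have $\int W\,d\pi\le\|\wf*\tau_c^{*2}\|_\infty\le Cg$. Here we use \eqref{eq:g} for the first two terms of $\wf$, and $\|\tf*\tau_c^{*2}\|_\infty\le C$ for the last two.

In each diagram below we distribute $|e^{mx_1}|$ along a route from $0$ to $x$, bound every line by $\tf$, and absorb the factors $D$. The same bounds justify differentiating the sums over $x$ term by term. We start with \eqref{eq:II}, and write $U=S\cup(T+x)$.

\emph{Step 1: Russo's formula.} Apply Russo's formula twice to $\P(0\lr x\off U)$, with clusters taken off $U$. An ordered pair of edges contributes $-1$ if $0$ and $x$ lie in distinct clusters and each of the two edges joins these clusters. It contributes $+1$ if the two edges link three distinct clusters in a chain from $0$ to $x$. Otherwise it contributes $0$.

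By the tree-graph and BK inequalities, the expected number of pairs of the first kind is at most $\sum_{w,w'}\tau(w)[\tau*D*\tau](w'-w)^2\,\tau(x-w')$. Their total contribution is thus at most $C\chi^2\tf^{*4}(0)\le C\chi^3g$.

For the second kind, let the edges be $v\sim u$ and $u'\sim y$, in their order along the chain. Condition on the cluster $B_U$ of $u$ off $U$, and let $Y=U\cup B_U$. These pairs contribute
\begin{equation}\label{eq:chain}
2\sum_{v\sim u,\ u'\sim y,\ x}e^{mx_1}\,\E\big[\1_{u'\in B_U}\,\P(0\lr v,\ y\lr x,\ 0\nlr x,\text{ all off }Y)\big].
\end{equation}

\emph{Step 2: separating the outer clusters.} Condition on the cluster of $0$ off $Y$. This shows that the inner probability in \eqref{eq:chain} differs from $\P(0\lr v\off Y)\P(y\lr x\off Y)$ by at most
\[
\sum_z\P(0\lr v,\ 0\lr z)\tau(z-y)\tau(x-z)\le\sum_{w,z}\tau(w)\tau(v-w)\tau(z-w)\tau(z-y)\tau(x-z).
\]
Multiplying by $\tau(u'-u)$ closes a loop of four lines, so the total error is again at most $C\chi^3g$.

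\emph{Step 3: removing the distant obstacles.} Take independent configurations $\omega^0,\omega^1,\omega^2$. Let $B$ and $B_U$ be the clusters of $u$ in $\omega^1$ and in $\omega^1$ off $U$. After Step 2, the expectation in \eqref{eq:chain} has become the probability of
\[
\mathcal F_1=\{0\lr v\off U\cup B_U\text{ in }\omega^0,\quad u'\in B_U,\quad y\lr x\off U\cup B_U\text{ in }\omega^2\}.
\]
The integral term in \eqref{eq:II} is exactly the same sum, with $\mathcal F_1$ replaced by
\[
\mathcal F_2=\{0\lr v\off S\cup B\text{ in }\omega^0,\quad u'\in B,\quad y\lr x\off B\cup(T+x)\text{ in }\omega^2\}.
\]
On either event, choose self-avoiding paths $\gamma^0$, $\gamma^1$, $\gamma^2$ that realise it, from $0$ to $v$, from $u$ to $u'$, and from $y$ to $x$.

On $\mathcal F_2\setminus\mathcal F_1$, one of the paths contains a vertex $z\in U$. On $\mathcal F_1\setminus\mathcal F_2$, one of $\gamma^0,\gamma^2$ contains a vertex $z'\in B\setminus B_U$. In the latter case, follow a self-avoiding path in $\omega^1$ from $z'$ until it first meets $\gamma^1$, at $w$ say. This path visits some $z\in U$, since $z'\notin B_U$. So $(u\lr w)\circ(w\lr u')\circ(w\lr z)\circ(z\lr z')$ occurs in $\omega^1$.

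Suppose that $z\in S$, and note that $\gamma^0$ avoids $S$. Apply BK and sum over all variables except $z$. Up to a constant, the four cases contribute as follows:
\[
\begin{array}{llll}
z\in\gamma^1:&\chi^2\,\tf^{*2}(z),\qquad&z\in\gamma^2:&\chi\,\tf^{*3}(z),\\[2pt]
z'\in\gamma^0:&\chi^2\,(\tf*\lf)(z),\qquad&z'\in\gamma^2:&\chi\,(\tf^{*2}*\lf)(z).
\end{array}
\]
In the third case, $\lf$ consists of the line from $z'$ to $z$ and the three lines $z'\to v$, $u\to w$, $w\to z$. In the fourth, it consists of the line from $w$ to $z$ and the three lines $w\to u'$, $y\to z'$, $z'\to z$. The sum over $z\in S$ is at most $C\chi^3W(S)$. The cases with $z\in T+x$ are the mirror images of these, and give $C\chi^3W(T)$. Since all terms are also $O(\chi^3)$, this proves \eqref{eq:II}.

For \eqref{eq:I}, Russo's formula gives
\[
\partial G(S,\emptyset)=\sum_{v\sim u,\ x}e^{mx_1}\E\big[\1_{x\in B_S}\P(0\lr v\off S\cup B_S)\big].
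\]
The integral in \eqref{eq:I} is the same sum with $B$ in place of $B_S$. Step 3 applies with $U=S$, $u'=x$ and no path $\gamma^2$. The two remaining cases contribute $C\chi\,\tf^{*2}(z)$ and $C\chi(\tf*\lf)(z)$. Both terms in \eqref{eq:I} are $O(\chi^2)$. \qed

\section{Asymptotic factorisation}\label{sec:soft}
We measure the failure of $G$ to factorise by
\[
\Delta(S,T)=\Delta(S,T;m)=G(S,T)-G(S,\emptyset)G(\emptyset,T)/Z .
\]
The goal of this section is the following result.

\begin{proposition}\label{pro:soft}
For all finite $S,T$, we have $\Delta(S,T;0)=o(\chi)$ as $\beta\uparrow\beta_c$.
\end{proposition}

\subsection{Clusters grow in proportion to their size}
Let $\chi^A(u)$ be the expected size of the cluster of $u$ off $A$, and let $h(A)=\sum_{v\in A}\sum_{u\sim v}\chi^A(u)$. By Russo's formula, $\E h(\C)=\partial\chi=\Gamma\chi^2$. Set
\[
V=\frac1{\chi^3}\E\Big[\frac{(h(\C)-\Gamma\chi|\C|)^2}{|\C|}\Big]=\frac1{\chi^3}\Big(\E\Big[\frac{h(\C)^2}{|\C|}\Big]-\frac{(\partial\chi)^2}\chi\Big).
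\]

\begin{lemma}\label{lem:V}
The function $V$ is summable, and $\Gamma$ has a positive limit as $\beta\uparrow\beta_c$.
\end{lemma}
\begin{proof}
The pair $(\beta,0)$ is admissible. For $m=0$ and $S=T=\emptyset$, the integral in \eqref{eq:II} equals $\E[h(\C)\sum_{u\sim0}\chi^\C(u)]$. By mass transport this is $\E[h(\C)^2/|\C|]$. Hence
\[
\partial\Gamma=\frac{\partial^2\chi}{\chi^2}-\frac{2(\partial\chi)^2}{\chi^3}=2\chi V+O(\chi g).
\]
Both claims follow, because $V\ge0$, $g$ is summable and $\Gamma\in[c,\Omega]$.
\end{proof}

\subsection{Merging averages out local statistics}
Call a function $\eta\ge0$ of $t$ \emph{negligible} if $\int_t^{t+1}\eta\to0$ as $t\to\infty$. For instance, $\sqrt V$ is negligible.

Let $\phi$ be a real function on finite sets such that $\phi(A)$ depends only on $A\cap\Lambda_R$. For $k\in[-\pi,\pi]^d$ define
\[
f(A)=\sum_{x\in A}e^{ik\cdot x}\phi(A-x),\qquad\Phi(A)=\frac{|f(A)|^2}{|A|},\qquad
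q=\frac{\E\Phi(\C)}\chi,\qquad b=\frac{\E f(\C)}\chi,
\]
with $\Phi(\emptyset)=0$.

\begin{lemma}\label{lem:dissip}
For every $z\ne0$ there are $c_z>0$ and a negligible $\eta_z$ such that, for all $k$,
\[
\frac{dq}{dt}\le-c_z\Big(q-|b|^2\cos(k\cdot z)-C_\phi\tau_c^{*3}(z)\Big)+\eta_z .
\]
Here $C_\phi$ does not depend on $z$, and $C_\phi,c_z,\eta_z$ depend on $\phi$ only through $R$ and a bound on $\|\phi\|_\infty$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on $R$ and $\|\phi\|_\infty$. Let
\[
F(A,B)=|B|\Phi(A)+|A|\Phi(B)-2\operatorname{Re}f(A)\overline{f(B)}
=|A||B|\,\Big|\frac{f(A)}{|A|}-\frac{f(B)}{|B|}\Big|^2 .
\]
The function $F$ is symmetric, and invariant under simultaneous translations. We have $|f(A)|\le C|A|$, and $|f(A')-f(A)|\le C|A'\setminus A|$ for $A\subset A'$. The same two bounds follow for $\Phi$. Thus
\begin{equation}\label{eq:F}
0\le F(A,B)\le C|A||B|,\qquad|F(A',B)-F(A,B)|\le C|B||A'\setminus A|.
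\end{equation}
Let $I(z)=\E[\1_{0\nlr z}F(\C(0),\C(z))]$ and $\mathcal I=\sum_{u\sim0}I(u)$.

\emph{Step 1: the derivative.} Write $A=\C(0)$ and $B=\C(u)$. Russo's formula, mass transport, and the symmetry between $A$ and $B$ give
\begin{align*}
\partial(\chi q)&=\sum_{u\sim0}\E\big[\1_{0\nlr u}|A|(\Phi(A\cup B)-\Phi(A))\big]\\
&=\frac12\sum_{u\sim0}\E\big[\1_{0\nlr u}(|f(A\cup B)|^2-|f(A)|^2-|f(B)|^2)\big].
\end{align*}
Let $N$ be the number of pairs $(a,a')\in A\times B$ with $a-a'\in\Lambda_R$. Then $|f(A\cup B)-f(A)-f(B)|\le CN$. By the BK and tree-graph inequalities, $\E[\1_{0\nlr u}(|A|+|B|)N]\le C\chi\|\tau^{*3}\|_\infty\le C\chi$. Therefore
\begin{align*}
\partial(\chi q)&=\sum_{u\sim0}\E\big[\1_{0\nlr u}\operatorname{Re}f(A)\overline{f(B)}\big]+O(\chi)\\
&=\sum_{u\sim0}\E\big[\1_{0\nlr u}|B|\Phi(A)\big]-\tfrac12\mathcal I+O(\chi).
\end{align*}
By conditioning on $A$ and mass transport, the last sum equals $\E[\Phi(\C)h(\C)/|\C|]$. By Cauchy--Schwarz, this is $\Gamma\chi^2q+O(\chi^2\sqrt V)$. Since $\partial\chi=\Gamma\chi^2$, we obtain
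\begin{equation}\label{eq:step1}
\frac{dq}{dt}=-\frac{\mathcal I}{2\Gamma\chi^2}+O\big(\chi^{-1}+\sqrt V\big).
\end{equation}

\emph{Step 2: distant clusters are almost independent.} Let $A=\C(0)$. Let $\tilde B$ be the cluster of $z$ in an independent configuration, and $B_A\subset\tilde B$ its cluster off $A$. Then $I(z)=\E F(A,B_A)$. Moreover
\[
\E\big[|A||\tilde B\setminus B_A|\big]\le\sum_{x,a,y}\P(0\lr x,\ 0\lr a)\tau(a-z)\tau(y-a)\le\chi^2\tau_c^{*3}(z).
\]
Also $\E F(A,\tilde B)=2\chi^2(q-|b|^2\cos(k\cdot z))$. So, by \eqref{eq:F},
\begin{equation}\label{eq:step2}
I(z)\ge2\chi^2\big(q-|b|^2\cos(k\cdot z)-C\tau_c^{*3}(z)\big).
\end{equation}

\emph{Step 3: making the clusters adjacent.} Fix a lattice path $0=v_0,\dots,v_n=z$. On $\{0\nlr z\}$, let $A=\C(0)$ and $B=\C(z)$, and let $i\ge1$ be the first index with $v_i\in B$. Open the edges of the path between $v_0$ and $v_{i-1}$. In the new configuration, the cluster of $v_i$ is still $B$, and the cluster of $v_{i-1}$ is $A'=\bigcup_{j<i}\C(v_j)$. For fixed $i$, the law of the new configuration has density at most $p^{-n}$ with respect to $\P$. Hence $\E[\1_{0\nlr z}F(A',B)]\le np^{-n}\mathcal I$.

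By \eqref{eq:F}, $F(A,B)\le F(A',B)+C|B|\min(|A|,|A'\setminus A|)$. The set $A'\setminus A$ is a union of at most $n$ clusters $\C(v_j)$, each distinct from $A$ and $B$. By BK, the expectation of the last term is at most
\[
Cn\chi\sum_{l\ge1}\P(|\C|\ge l)^2\le Cn\chi\big(l_0+\chi\,\P_{\beta_c}(|\C|\ge l_0)\big)\qquad\text{for every }l_0 .
\]
This is $o(\chi^2)$ by \eqref{eq:known}. Thus $I(z)\le np^{-n}\mathcal I+o(\chi^2)$, uniformly in $k$. Combining this with \eqref{eq:step1}, \eqref{eq:step2} and $\mathcal I\ge0$ proves the lemma.
\end{proof}

We use Lemma \ref{lem:dissip} through the following elementary fact.

\begin{lemma}\label{lem:ode}
Let $c,\delta,\lambda>0$ and $\lambda'\ge\lambda+\delta$, and let $\eta$ be negligible. There is $t_1$ with the following property. Suppose that $q\ge0$ is $C^1$, that $dq/dt\le-c+\eta$ whenever $q\in[\lambda,\lambda']$, and that $q(t_0)\le\lambda'-\delta$ for some $t_0\ge t_1$. Then $q(t)\le\lambda+\delta$ for all $t\ge t_0+2\lambda'/c$.
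\end{lemma}
\begin{proof}
Choose $t_1$ such that $\int_{t'}^t\eta\le(\delta+c(t-t'))/2$ for $t\ge t'\ge t_1$. On any such interval spent in $[\lambda,\lambda']$, we have $q(t)-q(t')\le(\delta-c(t-t'))/2$. So $q$ never reaches $\lambda'$, is at most $\lambda$ at some time before $t_0+2\lambda'/c$, and afterwards stays below $\lambda+\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:soft}]
Take $k=0$, and let
\[
\operatorname{Var}(\phi)=\min_{a\in\mathbb R}\ \chi^{-1}\E\big[(f(\C)-a|\C|)^2/|\C|\big].
\]
The minimum is attained at $a=\E f(\C)/\chi$, which is bounded by $\|\phi\|_\infty$. So the derivative of $\operatorname{Var}(\phi)$ is that of the function $q$ associated with $\phi-a$, with $a$ frozen. For this function $b=0$ at the current time. Lemmas \ref{lem:dissip} and \ref{lem:ode} give $\limsup\operatorname{Var}(\phi)\le C_\phi\tau_c^{*3}(z)$ for every $z\neq0$. By \eqref{eq:known}, $\operatorname{Var}(\phi)\to0$.

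Let $e(A,S)$ be the number of lattice edges between $A$ and $S$, and let $\phi_S(A)=\1_{A\cap S=\emptyset}\,e^{\beta e(A,S)}$. Summing over the possible clusters of $0$ gives $\P(0\lr x\off U)=\E[\1_{x\in\C}\phi_U(\C)]$. For all but finitely many $x$, the sets $S$ and $T+x$ are disjoint, and then $\phi_{S\cup(T+x)}(\C)=\phi_S(\C)\phi_T(\C-x)$. Let $f_S,f_T$ be the functions $f$ associated with $\phi_S,\phi_T$. By mass transport,
\[
\Delta(S,T;0)=\E\Big[\frac{f_S(\C)f_T(\C)}{|\C|}\Big]-\frac{\E f_S(\C)\,\E f_T(\C)}\chi+O(1).
\]
By Cauchy--Schwarz, $|\Delta(S,T;0)|\le\chi\sqrt{\operatorname{Var}(\phi_S)\operatorname{Var}(\phi_T)}+O(1)$. For a fixed large $R$, the function $\phi_S$ is a linear combination, with bounded coefficients, of the finitely many indicators $\1_{A\cap\Lambda_R=Y}$. Since $\sqrt{\operatorname{Var}}$ is a seminorm, $\operatorname{Var}(\phi_S)\to0$, and likewise for $T$.
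\end{proof}

\section{Summable errors}\label{sec:summable}
The goal of this section is the following estimate.

\begin{proposition}\label{pro:summable}
If $\eps_0$ is small enough, there is a summable function $\gamma$ such that, for every admissible $(\beta,\kappa)$ and $|m|\le\kappa$,
\[
\Big|\frac{\partial Z(m)}{Z(m)^2}-\Gamma\Big|\le\gamma(\beta).
\]
\end{proposition}

For $j\in\{1,2\}$, let
\[
E_j=E_j(\beta,m)=\sup_{\pi,\pi'\in\Nc}\|\Delta/\chi\|_{L^j(\pi\otimes\pi')}.
\]
We have $E_1\le E_2\le C$.

\begin{lemma}\label{lem:small}
There is $C$ such that, for every $\eps_0$, there is $\beta_1<\beta_c$ with the following property: $E_2(\beta,m)\le C\sqrt{\eps_0}$ whenever $\beta\ge\beta_1$, $(\beta,\kappa)$ is admissible and $|m|\le\kappa$.
\end{lemma}
\begin{proof}
We have $(e^r-1)^2\le2(\cosh2r-1)$ for $r\ge0$. So Cauchy--Schwarz gives $|G(S,T;m)-G(S,T;0)|\le\chi\sqrt{2\eps_0}$, and it suffices to prove that $E_2(\beta,0)\to0$.

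By BK, replacing $S$ by $S\cap\Lambda_R$ changes $\Delta(S,T;0)/\chi$ by at most $C\min(1,\sum_{z\in S\setminus\Lambda_R}\tau_c(z))$. For $\pi\in\Nc$, the $L^2(\pi)$ norm of this error is at most $C\sqrt{\zeta_R}$, where
\[
\zeta_R=\sup_y\sum_{z\notin\Lambda_R}\tau_c(z)\tau_c^{*2}(z-y).
\]
This sum tends to $0$ as $R\to\infty$ for each $y$. It is also at most $\tau_c^{*3}(y)$, which tends to $0$ as $y\to\infty$. So $\zeta_R\to0$. We truncate $T$ in the same way, and apply Proposition \ref{pro:soft} to the finitely many pairs $S,T\subset\Lambda_R$.
\end{proof}

Let $\theta(S)=\theta(S;m)=G(S,\emptyset)/Z$ and $\tilde\theta(T)=G(\emptyset,T)/Z=\theta(T;-m)$. Both are bounded.

\begin{lemma}\label{lem:theta}
If $\eps_0$ is small enough, there is a summable function $\bar e$ such that $\int|\partial\theta|\,d\pi\le\chi\,\bar e(\beta)$ for every admissible $(\beta,\kappa)$, $|m|\le\kappa$ and $\pi\in\Nc$.
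\end{lemma}
\begin{proof}
Applying \eqref{eq:I} to $S$ and to $\emptyset$ gives
\begin{equation}\label{eq:dtheta}
Z\,\partial\theta(S)=\partial G(S,\emptyset)-\theta(S)\,\partial Z=\int\Delta(S,B)\,d\nu(B)+O\big(\chi^2\min(1,W(S))\big).
\end{equation}
By Lemma \ref{lem:nu}, $\int|\partial\theta|\,d\pi\le C\chi(E_1+g)$. It remains to bound $E_1$ by a summable function that does not depend on $m$.

Differentiating $\Delta=G-\theta\tilde\theta Z$ twice gives
\[
\partial^2\Delta=\Big[\partial^2G(S,T)-\theta\,\partial^2G(\emptyset,T)-\tilde\theta\,\partial^2G(S,\emptyset)+\theta\tilde\theta\,\partial^2Z\Big]-2Z\,\partial\theta\,\partial\tilde\theta,
\]
where $\theta=\theta(S)$ and $\tilde\theta=\tilde\theta(T)$. Apply \eqref{eq:II} to the four terms in the bracket. The main terms combine into
\[
2\int\Delta(S,B)\,\Delta(B',T)\,d\nu^{(2)}(B,B').
\]
Let $\mathsf n(S)$ and $\tilde{\mathsf n}(T)$ be the $L^2(\pi_\beta)$ norms of $\Delta(S,\cdot)/\chi$ and $\Delta(\cdot,T)/\chi$. They are bounded. We bound the last integral by Cauchy--Schwarz and Lemma \ref{lem:nu}. We bound $\partial\theta$ by \eqref{eq:dtheta}, and $\partial\tilde\theta$ by \eqref{eq:dtheta} at $-m$. This yields
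\[
|\partial^2\Delta(S,T)|\le C\chi^3\Big(\mathsf n(S)\,\tilde{\mathsf n}(T)+\min(1,g+W(S)+W(T))\Big).
\]
Under $\pi\otimes\pi'$ with $\pi,\pi'\in\Nc$, the product $\mathsf n\tilde{\mathsf n}$ has $L^1$ and $L^2$ norms at most $E_2^2$. The minimum has $L^j$ norm at most $Cg^{1/j}$.

These bounds hold at every $s\in[\beta_0,\beta]$, since $(s,\kappa)$ is admissible. Let $\beta_1$ be as in Lemma \ref{lem:small}, let $t_1=\log\chi_{\beta_1}$, and suppose that $\beta\ge\beta_1$. Taylor's formula gives
\[
|\Delta_\beta|\le|\Delta_{\beta_1}|+(\beta-\beta_1)|\partial\Delta_{\beta_1}|+\int_{\beta_1}^\beta(\beta-s)|\partial^2\Delta_s|\,ds .
\]
Since $\beta-s\le C/\chi_s$, Minkowski's inequality gives, for $j\in\{1,2\}$,
\begin{equation}\label{eq:Ej}
e^tE_j(t)\le Ce^{t_1}+C_2\int_{t_1}^te^{t'}\big(E_2(t')^2+g(t')^{1/j}\big)\,dt'.
\end{equation}
Here $C_2$ depends neither on $\eps_0$ nor on $\beta_1$. We now fix $\eps_0$ so small that Lemma \ref{lem:small} gives $C_2E_2\le1/2$ after time $t_1$. From now on, constants may depend on $\eps_0$ and $t_1$. Gr\"onwall's lemma applied to \eqref{eq:Ej} with $j=2$ gives
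\[
E_2(t)\le\bar E(t):=Ce^{-t/2}+C\int_{t_1}^te^{-(t-t')/2}\sqrt{g(t')}\,dt' .
\]
By Young's inequality and Lemma \ref{lem:g}, $\bar E^2$ is summable. Then \eqref{eq:Ej} with $j=1$ gives
\[
E_1(t)\le Ce^{-t}+C\int_{t_1}^te^{-(t-t')}(\bar E^2+g)(t')\,dt',
\]
and the right-hand side is summable. For $t\le t_1$ we use $E_1\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:summable}]
We may assume that $\kappa>0$. For $|m|,|m'|\le\kappa$, let
\[
M(m,m')=\frac1{Z(m)Z(m')}\sum_{u\sim0}\sum_{x,y}e^{-mx_1+m'y_1}\,\P(x\lr0,\ u\lr y,\ 0\nlr u).
\]
By Russo's formula, $M(m,m)=\partial Z(m)/Z(m)^2$. In particular $M(0,0)=\Gamma$. The reflection $w\mapsto u-w$ exchanges $m$ and $m'$, up to a factor $e^{(m'-m)u_1}$ in each term. Hence
\begin{equation}\label{eq:swap}
|M(m,m')-M(m',m)|\le C\kappa\le Ce^{-\alpha t}.
\end{equation}
Conditioning on $\C(u)$ gives $M(m,m')=\int\theta_\beta(B;-m)\,d\mu(B)$, where $\mu=\nu_{m'}/Z(m')$ satisfies $|\mu|\le C\pi_\beta$.

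Keep $\mu$ fixed, and let $s\in[\beta_0,\beta]$. The function $m\mapsto\int\partial\theta_s(B;-m)\,d\mu(B)$ is holomorphic on $\{|m|\le\kappa_s\}$. By Lemma \ref{lem:theta} it is bounded there by $C\chi_s\bar e(s)$. By the Schwarz lemma, its values at $0$ and at $m$ differ by at most $C\chi_s\bar e(s)\kappa/\kappa_s$. In the same way, $\theta_{\beta_0}$ varies by at most $C\kappa/\kappa_{\beta_0}$. Since $\kappa/\kappa_s=(\chi_s/\chi_\beta)^\alpha$, integrating over $s$ gives
\begin{equation}\label{eq:one}
|M(m,m')-M(0,m')|\le Ce^{-\alpha t}+C\int_{\log\chi_{\beta_0}}^te^{-\alpha(t-t')}\bar e(t')\,dt'.
\end{equation}
The right-hand side is summable. We pass from $M(m,m)$ to $M(0,m)$, $M(m,0)$ and $M(0,0)$ by using \eqref{eq:one}, \eqref{eq:swap} and \eqref{eq:one} in turn.
\end{proof}

\section{Renormalisation of the correlation length}\label{sec:flow}
In this section we prove Theorem \ref{thm:gyration} and show that $d>6$. Let
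\[
\psi(m)=\frac1\chi-\frac1{Z(m)}=\tfrac12\sigma^2m^2+O(m^4).
\]
If $(\beta,\kappa)$ is admissible and $\kappa>0$, then $\partial\psi=\partial Z/Z^2-\Gamma$ is holomorphic on $\{|m|\le\kappa\}$. It is even and vanishes at $0$. Proposition \ref{pro:summable} and the Schwarz lemma give
\begin{equation}\label{eq:flow}
|\partial\psi(m)|\le\gamma\,|m|^2/\kappa^2\quad\text{for }|m|\le\kappa,\qquad|\partial\sigma^2|\le2\gamma/\kappa^2 .
\end{equation}

\subsection{Initialisation}
We first find scales at which an admissible tilt is comparable to $1/\xi_2$.

\begin{lemma}\label{lem:init}
There is $c_1>0$ such that there are admissible pairs $(\beta_1,\kappa)$, with $\beta_1$ arbitrarily close to $\beta_c$, satisfying $\kappa^2\sigma_{\beta_1}^2\chi_{\beta_1}\ge c_1$.
\end{lemma}
\begin{proof}
Let $\kappa^*(s)=\sup\{\kappa:H_s(\kappa)\le\eps_0\}$. By exponential decay, $\kappa^*$ is bounded away from $0$ on compact subsets of $[\beta_0,\beta_c)$. By \eqref{eq:H}, $\kappa^*(s)\chi_s^\alpha\to0$. So there are $\beta_2$ arbitrarily close to $\beta_c$ such that
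\[
\kappa^*(\beta_2)\chi_{\beta_2}^\alpha\le2\kappa^*(s)\chi_s^\alpha\qquad\text{for all }s\in[\beta_0,\beta_2].
\]
Let $\kappa=2\kappa^*(\beta_2)$, and define $\beta_1$ by $\chi_{\beta_2}^\alpha=8\chi_{\beta_1}^\alpha$. Then $\kappa^*(s)\ge2\kappa(\chi_{\beta_1}/\chi_s)^\alpha$ for $s\le\beta_1$. So $(\beta_1,\kappa)$ is admissible when $\beta_2$ is close enough to $\beta_c$.

Since $H_{\beta_2}(\kappa)>\eps_0$, Lemma \ref{lem:gronwall} gives $H_{\beta_1}(\kappa)\ge8^{-C_1/\alpha}\eps_0$. On the other hand, $(\cosh r-1)^2\le r^2(\cosh2r-1)$ for all real $r$. So Cauchy--Schwarz gives, at $\beta_1$,
\[
H(\kappa)^2\le\kappa^2\sigma^2\chi\,H(2\kappa)\le\kappa^2\sigma^2\chi .\qedhere
\]
\end{proof}

\subsection{Induction: proof of Theorem \ref{thm:gyration}}
Let $\lambda^2=4^{-C_1-1}$. Take $(\beta_1,\kappa)$ as in Lemma \ref{lem:init}, with $\beta_1$ so close to $\beta_c$ that
\[
\delta:=\int_{\beta_1}^{\beta_c}\gamma\chi\,d\beta\le\lambda^2\min(\eps_0,c_1/4).
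\]
For $s\ge\beta_1$, let $r_s=\lambda\kappa(\chi_{\beta_1}/\chi_s)^{1/2}$. We claim that
\begin{equation}\label{eq:claim}
H_s(2r_s)\le\eps_0\qquad\text{for all }s\in[\beta_1,\beta_c).
\end{equation}
Since $r_s\chi_s^\alpha$ is decreasing and $(\beta_1,\kappa)$ is admissible, if \eqref{eq:claim} holds up to time $s$ then $(s,r_s)$ is admissible.

We prove \eqref{eq:claim} for $\chi_s\le4^n\chi_{\beta_1}$ by induction on $n$. For $n=1$, \eqref{eq:H} gives $H_{\beta_1}(2r_s)\le\lambda^2\eps_0$, and Lemma \ref{lem:gronwall} applies. For larger $\chi_s$, define $s'>\beta_1$ by $\chi_{s'}=\chi_s/4$, and let $r=r_{s'}=2r_s$. By the induction hypothesis, $(\beta,r_\beta)$ is admissible for $\beta\in[\beta_1,s']$, and $H_{s'}(r)\le1$. So \eqref{eq:flow} and \eqref{eq:H} give
\[
\frac{H_{s'}(r)}{2\chi_{s'}}\le\psi_{s'}(r)\le\frac{H_{\beta_1}(r)}{\chi_{\beta_1}}+\int_{\beta_1}^{s'}\gamma(\beta)\frac{r^2}{r_\beta^2}\,d\beta
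\le\frac{\lambda^2\eps_0+\delta}{\chi_{s'}} .
\]
Thus $H_{s'}(r)\le4\lambda^2\eps_0=4^{-C_1}\eps_0$. Lemma \ref{lem:gronwall} now gives $H_s(r)\le\eps_0$, which completes the induction.

The second bound in \eqref{eq:flow} then yields
\[
\int_{\beta_1}^{\beta_c}|\partial\sigma^2|\,d\beta\le\frac{2\delta}{\lambda^2\kappa^2\chi_{\beta_1}}\le\frac{2\delta}{\lambda^2c_1}\,\sigma^2_{\beta_1}\le\frac12\sigma^2_{\beta_1}.
\]
So $\sigma^2$ has a positive and finite limit. By Lemma \ref{lem:V}, so does $(\beta_c-\beta)\chi$. Since $\xi_2^2=d\sigma^2\chi$, the two asymptotics in Theorem \ref{thm:gyration} follow. Finally, \eqref{eq:claim}, the symmetry between the coordinates, and exponential decay for $\beta\le\beta_1$ give
\begin{equation}\label{eq:expmoment}
\sum_x\tau(x)e^{c\|x\|_2/\sqrt\chi}\le C\chi\qquad\text{for all }\beta\in[\beta_0,\beta_c).
\end{equation}
\qed

\begin{corollary}\label{cor:dim}
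We have $d>6$.
\end{corollary}
\begin{proof}
By \eqref{eq:expmoment}, at least half of the mass $\chi^2$ of $\tau^{*2}$ lies in a ball of radius $C\sqrt\chi$. By \eqref{eq:g} and Cauchy--Schwarz,
\[
g\ge\chi^{-1}\sum_x\tau^{*2}(x)^2\ge c\,\chi^{3-d/2}.
\]
But $g\to0$ by Lemma \ref{lem:g}.
\end{proof}

\section{Pointwise bound for the two-point function}\label{sec:pointwise}
We first show that $\hat\tau$ is small at frequencies above $\chi^{-1/2}$. This bounds a high convolution power of $\tau$, which in turn bounds $\tau_c$.

\subsection{High frequencies}
\begin{lemma}\label{lem:high}
For every $\eps>0$ there is $R$ such that $\hat\tau(k)\le\eps\chi$ for all $\beta\in[\beta_0,\beta_c)$ and all $k\in[-\pi,\pi]^d$ with $\|k\|_2\ge R/\sqrt\chi$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:dissip} with $\phi=1$, so that $q=b=\hat\tau(k)/\chi\in[0,1]$. Under the probability $\tau/\chi$, the variable $k\cdot x$ has second moment $\|k\|_2^2\sigma^2\chi\ge c\|k\|_2^2\chi$. By \eqref{eq:expmoment}, its fourth moment is at most $C\|k\|_2^4\chi^2$. So there are $a>0$ and $\delta\in(0,1/4)$ such that $q\le1-2\delta$ whenever $\|k\|_2^2\chi=a$. For $k\ne0$ this happens at time $t_k=\log(a/\|k\|_2^2)$.

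We may assume that $\eps<\delta$. For $q\in[\eps/2,1-\delta]$ we have $q-q^2\ge\eps\delta/2$. Choose $z$ with $C_\phi\tau_c^{*3}(z)\le\eps\delta/4$. Lemmas \ref{lem:dissip} and \ref{lem:ode} then give $t_1$ and $t_2$ such that, if $t_k\ge t_1$, then $q\le\eps$ for all $t\ge t_k+t_2$.

The remaining nonzero frequencies lie in a compact set that does not contain $0$. For each $k$ in this set, there are arbitrarily large $z$ with $\cos(k\cdot z)<1/2$. We take one with $C_\phi\tau_c^{*3}(z)\le\eps/8$, and by compactness finitely many $z$ suffice. For such $z$, Lemma \ref{lem:dissip} gives $dq/dt\le-c_z\eps/8+\eta_z$ whenever $q\ge\eps/2$. By Lemma \ref{lem:ode}, $q\le\eps$ for all large $t$, uniformly over these frequencies.

For $R$ large enough, the condition $\|k\|_2\ge R/\sqrt\chi$ implies both that $t\ge t_k+t_2$ and that $t$ is large.
\end{proof}

\begin{lemma}\label{lem:power}
We have $\|\tau^{*d}\|_\infty\le C\chi^{d/2}$.
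\end{lemma}
\begin{proof}
Let $J=\|\tau^{*d}\|_\infty=\tau^{*d}(0)=\int\hat\tau^d$. By \eqref{eq:basic} and Lemma \ref{lem:high},
\[
\partial J\le d\,\Omega\int\hat\tau^{d+1}\le d\,\Omega\big(\eps\chi J+CR^d\chi^{1+d/2}\big).
\]
For $\eps$ small enough, this gives $dJ/dt\le J/2+Ce^{td/2}$. We conclude by Gr\"onwall's lemma.
\end{proof}

\subsection{The critical two-point function}\label{sec:pointwiseproof}
\begin{proposition}\label{pro:pointwise}
We have $\tau_c(x)\le C\langle x\rangle^{2-d}$ for all $x$.
\end{proposition}
\begin{proof}
We may assume that $\|x\|_1\ge dL$. Put independent rate-one Poisson processes on the edges, and declare an edge open at time $s$ if it has a point in $[0,s]$. On the event that $0\lr x$ at time $\beta_c$, choose a self-avoiding open path from $0$ to $x$, as a function of the configuration at that time. Its length $\ell$ is at least $d$. Given that configuration, the edges of the path are closed at time $s$ independently, with probability $r(s)=(e^{-s}-e^{-\beta_c})/(1-e^{-\beta_c})$. We have
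\[
\int_0^1\binom\ell d r^d(1-r)^{\ell-d}\,\frac{dr}r=\frac1d,\qquad\frac{|r'(s)|}{r(s)}\le\frac C{\beta_c-s}.
\]
Therefore
\[
\tau_c(x)\le C\int_0^{\beta_c}P_s(x)\,\frac{ds}{\beta_c-s},
\]
where $P_s(x)$ is the probability that the chosen path exists and has exactly $d$ closed edges at time $s$. These $d$ edges have a point in $(s,\beta_c]$, and such points are independent of the configuration at time $s$. So, by BK,
\[
P_s(x)\le(\beta_c-s)^d\,\big[(\tau_s*D)^{*d}*\tau_s\big](x).
\]

Let $s\ge\beta_0$. In a convolution of $d+1$ factors evaluated at $x$, one factor has a displacement of at least $\|x\|_2/(d+1)$. We bound the sum over this displacement by \eqref{eq:expmoment}, and the other $d$ factors by Lemma \ref{lem:power}. This gives
\[
P_s(x)\le C\chi_s^{-d}\,\tau_s^{*(d+1)}(x)\le C\chi_s^{1-d/2}e^{-c\|x\|_2/\sqrt{\chi_s}} .
\]
By monotonicity of $\tau_s$, the range $s\le\beta_0$ contributes at most $Ce^{-c\|x\|_2}$. Since $ds/(\beta_c-s)\asymp dt$, we conclude that
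\[
\tau_c(x)\le Ce^{-c\|x\|_2}+C\int_{\mathbb R}e^{(1-d/2)t}\exp\big(-c\|x\|_2e^{-t/2}\big)\,dt\le C\|x\|_2^{2-d}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and of its corollaries}
\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:low}]
Corollary \ref{cor:dim} and Proposition \ref{pro:pointwise} show that (a) implies (b). This already gives Corollary \ref{cor:low}. If (b) holds with constant $C$, then $\tau_{p_0}\le C\langle\cdot\rangle^{2-d}$ for every $p_0<p_c$, and $\chi(p_0)\ge\mathsf f(C)$ for $p_0$ close to $p_c$. So (c) holds by the theorem of \cite{BR} quoted in the introduction. Finally (c) implies (a), because $\sum_{x,y}(\langle x\rangle\langle y-x\rangle\langle y\rangle)^{2-d}$ is finite for $d>6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
For a finite set $S\ni0$, let
\[
\varphi_p(S)=p\sum_{x\in S}\ \sum_{y\notin S,\ y\sim x}\P_p(0\lr x\text{ in }S).
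\]
By \cite{DT}, $p<p_c$ if and only if $\varphi_p(S)<1$ for some such $S$, and in that case $\chi(p)\le|S|/(1-\varphi_p(S))$.

Given $K$, run two procedures in parallel. The first is the semi-decision procedure of \cite{BR} for \eqref{A}, which we omit if $d\le6$. The second searches for a rational $p$, a set $S$ with $\varphi_p(S)<1$, and a finite box in which the restricted triangle diagram at $p$ exceeds $K$. If (c) holds, the first procedure halts. Otherwise Theorem \ref{thm:main} gives $\nabla(p)\uparrow\infty$ as $p\uparrow p_c$, and the second one halts. Set $\mathsf g(K)=1$ if the first halts first. Otherwise, let $\mathsf g(K)$ be the least integer larger than $|S|/(1-\varphi_p(S))$.

Suppose that $\nabla(p_0)\le K$ and $\chi(p_0)\ge\mathsf g(K)$. If the second procedure had defined $\mathsf g(K)$, we would have $p_0>p$, and hence $\nabla(p_0)>K$. So the first one halted, and (c) holds. Conversely, under (a) we take $K\ge\nabla(p_c)$ and $p_0$ close to $p_c$.
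\end{proof}

\end{document}
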